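\documentclass[reqno,a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^3}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}
\newcommand{\sE}{\mathsf E}\newcommand{\sU}{\mathsf U}
\newcommand{\sj}{\mathsf j}\newcommand{\dd}{\mathfrak d}
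\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Vlasov--Maxwell limit for non-relativistic quantum\\
electrodynamics with a diverging ultraviolet cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ fermions on the three-dimensional torus, coupled to the quantized
electromagnetic field by the Pauli--Fierz Hamiltonian, in the combined mean-field and
semiclassical regime. The ultraviolet cutoff $\Lambda$ may diverge at any rate
$\Lambda=o(N^{1/3})$. For a class of mixed states and of Slater determinants we prove
convergence to the Vlasov--Maxwell system for point charges, with no regularization, on
any time interval on which the limit solution is regular. The fields converge in the
energy norm, and the rate is algebraic.
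\end{abstract}

\section{Introduction}
This paper concerns the microscopic origin of the Vlasov--Maxwell system
\begin{equation}\label{VM}
\left\{\begin{array}{l}
\p_tf+v\cdot\nabla_xf+(\sE+v\times\sB)\cdot\nabla_vf=0,\\[2pt]
\p_t\sE=\curl\sB-\sj,\qquad \p_t\sB=-\curl\sE,\\[2pt]
\dv\sE=\rho-1,\qquad \dv\sB=0,
\end{array}\right.
\end{equation}
where $x\in\T=\R^3/\mathbb Z^3$, $v\in\R^3$, $\rho=\int f\,dv$ and $\sj=\int vf\,dv$.
The microscopic model is the Pauli--Fierz model of non-relativistic quantum
electrodynamics \cite{SpohnBook}, for $N$ spinless fermions of charge $N^{-1/2}$ and
Planck constant $\e\sim N^{-1/3}$. Its definition requires an ultraviolet cutoff
$\Lambda$, which spreads each charge over a distance $1/\Lambda$. To reach \eqref{VM}
one has to let $\Lambda$ diverge with $N$.

For instantaneous interactions, the passage from many fermions to a Vlasov equation goes
back to \cite{NS,Spohn}. See \cite{CLL,CLS} for singular potentials, and \cite{CS} for
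an external magnetic field. When the electromagnetic field is dynamical, the closest
results that we know are the following.\\
(A) For a \emph{fixed} charge profile, Leopold \cite{Leopold}, building on
Leopold--Saffirio \cite{LS}, passed from the Pauli--Fierz dynamics in $\R^3$ to a
Vlasov--Maxwell system in which both the current and the force are mollified. Golse
\cite{Golse} had obtained such a regularized system from classical particles.\\
(B) For \emph{classical} relativistic rigid charges of radius $N^{-\alpha}$ with
$\alpha<1/12$, Lazarovici \cite{Laz} obtained the relativistic system without
regularization.

We go beyond these results in two respects.
\begin{enumerate}
\item Starting from the quantum many-body dynamics, we obtain \eqref{VM} itself. To our
knowledge no such derivation was available.
\item We only ask that $\Lambda\to\infty$ and $\Lambda=o(N^{1/3})$. Thus the radius of a
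charge may be any vanishing length that is large compared with the interparticle
distance. For convergence of the fields in mean square this range is optimal, since the
zero-point energy per particle is of order $(\e\Lambda)^4$.
\end{enumerate}
There are also restrictions. We work on the torus with non-relativistic kinetic energy.
The limit solution must be regular, and its initial datum must satisfy one of the two
conditions of Section~\ref{s:sol}.

The difficulty is that, uniformly in $\Lambda$, the Lorentz force is bounded only in
$L^2$. Our starting point is an idea of Figalli, Ligab\`o and Paul \cite{FLP}. An upper
bound on a density matrix is preserved by any unitary evolution, and in the
semiclassical limit it can take the place of regularity of the force. They use this for
one particle in a given rough potential. We use it at two levels. For the one-particle
density matrix the bound is the Pauli principle, and it allows us to estimate all
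semiclassical errors by integral norms of the fields. For the full density matrix the
bound is $\Gamma\le e^{-Ns}$, or more generally a lower bound on the entropy. It leads
to an $L^2$ estimate on the fluctuations of velocity averages, which is the estimate that
an $L^2$ force requires.

We combine this with the relative entropy method of Yau \cite{Yau} (see \cite{NY} for
fermions and \cite{JW} for mean-field limits) and with a modulated energy in the spirit
of Brenier \cite{Brenier}. The use of commuting phase-space cells goes back to von
Neumann. Logarithmic weights in a Gronwall functional were used in \cite{LP}.

\section{The main result}
\subsection{Setting}
Let $(2\pi\e)^3N=1$ and $\Lambda\ge1$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the
norm and scalar product of $L^2(\T)$, and $P_\Lambda$ for the projection on the Fourier
modes $k\in2\pi\mathbb Z^3$ with $|k|\le\Lambda$. Let $\cA$ be the finite-dimensional
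Euclidean space of real divergence-free vector fields in the range of $P_\Lambda$,
constants included. The Hilbert space is
\[
\textstyle\bigwedge^NL^2(\T)\otimes L^2(\cA).
\]
The vector potential $A\in\cA$ acts by multiplication, and its conjugate momentum is
$\Xi=-i(\e/N)\nabla_A$. The Coulomb potential and the fields are
\[
U=(-\Delta)^{-1}P_\Lambda\Big(\frac1N\sum_j\delta_{x_j}-1\Big),\qquad
E=-\Xi-\nabla U,\qquad B=\curl A .
\]
For a one-particle operator $X$ we put $\av X=N^{-1}\sum_jX_j$. With $p=-i\e\nabla$, the
energy per particle is the operator
\[
\cH=\cT+\tfrac12\|E\|^2+\tfrac12\|B\|^2,\qquad
\cT=\av{h_A},\qquad h_A=\tfrac12|p-A(x)|^2,
\]
defined through its quadratic form. Up to an additive constant, $N\cH$ is the
Pauli--Fierz Hamiltonian in the Coulomb gauge. The modes above the cutoff are decoupled
and have been omitted. A density matrix evolves according to
\begin{equation}\label{vN}
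i\e\p_t\Gamma_t=[N\cH,\Gamma_t].
\end{equation}
We write $\E\,O=\tr(O\Gamma_t)$, the time being understood, and
$O\circ O'=\frac12(OO'+O'O)$.

\subsection{The solutions of the Vlasov--Maxwell system}\label{s:sol}
Fix a solution of \eqref{VM} on $[0,T]$ with $\sE,\sB\in C^\infty$, $\int\sB=0$,
$0\le f\le1$ and $\iint f=1$. We assume that it is of one of the following types.
\begin{enumerate}
\item[(a)] \emph{Positive temperature.} The function $f$ is smooth and compactly
supported. For some $\gamma<5/2$, the function $\Theta_0=\log((1-f_0)/f_0)$ satisfies
\begin{equation}\label{flat}
|\nabla_{x,v}\Theta_0|\le C(1+|\Theta_0|)^\gamma\qquad\text{on }\{0<f_0<1\}.
\end{equation}
\item[(b)] \emph{Zero temperature.} We have $f=\one_{\{\Theta<0\}}$, where $\Theta$ is
smooth, solves the first equation of \eqref{VM}, and equals $1$ for large $|v|$.
Moreover $\nabla_v\Theta\ne0$ on $\{\Theta=0\}$.
\end{enumerate}
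Choose smooth potentials with $\sB=\curl\sA$, $\sE=-\p_t\sA-\nabla\sU$ and $\dv\sA=0$,
and pass to canonical variables:
\[
g(t,x,p)=f(t,x,p-\sA(t,x)),\qquad g[b]=\iint b\,g\,dx\,dp .
\]
Fix any $R\ge3$ such that $g$, and in case (b) also $\Theta(t,x,p-\sA)-1$, vanishes for
$|p|\ge R-2$. By a \emph{symbol} we mean a smooth function $b(x,p)$ supported in
$\{|p|\le R\}$. Its Weyl quantization $\Op b$ is recalled in the Appendix. Constants $C$
depend only on the solution, its potentials, $T$ and $R$.

\subsection{Conditions on the initial state and main theorem}
We measure the distance between the quantum and the classical evolution by
\begin{align*}
\cE(t)={}&\sup_b\E\big(\av{\Op b}-g[b]\big)^2
+\E\big[\|E-\sE\|^2+\|A-\sA\|_{H^1}^2\big]\\
&+\Big|\E\,\cT-\frac12\iint|v|^2f\Big|,
\end{align*}
where the supremum is over real symbols with $\|b\|_{C^{20}}\le1$. Let
$S(\Gamma)=-\tr\Gamma\log\Gamma$ and $s(q)=-q\log q-(1-q)\log(1-q)$. The size of the
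initial state enters through
\[
\sigma=\Big(\iint s(f_0)-\frac{S(\Gamma_0)}N\Big)_+ .
\]
For instance, $\sigma\to0$ if $\Gamma_0\le\exp(-N\iint s(f_0)+o(N))\,\mathrm{Id}$. In
case (b) we have $\sigma=0$ for every state.

\begin{theorem}\label{main}
Let $(f,\sE,\sB)$ be as in Section~\ref{s:sol}, and let $\Gamma_t$ solve \eqref{vN}. If
\[
\dd:=\cE(0)+\sigma+\Lambda^{-1}+\e\Lambda\le1,
\]
then
\[
\sup_{t\in[0,T]}\cE(t)\le C\,\dd^{\,\beta},
\]
where $\beta>0$ is an absolute constant and $C$ does not depend on $N$, $\Lambda$ or
$\Gamma_0$.
\end{theorem}

The operators $\av{\Op b}$ are uniformly bounded. Hence, when $\dd\to0$, the theorem
gives $\E\prod_{i\le n}\av{\Op b_i}\to\prod_{i\le n}g[b_i]$ for any symbols $b_i$. In
other words, the $n$-particle Wigner functions converge to $g^{\otimes n}$. We have not
tried to optimize $\beta$.

\section{Examples}
\subsection{Classical data}
Let $F$ be a smooth compactly supported probability density with $\max F<1$. For small
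$\iota>0$, the normalization of $Fe^{-\iota/F}$ satisfies \eqref{flat} with $\gamma=2$,
and it tends uniformly to $F$ as $\iota\to0$. Examples of type (b) are the local Fermi
balls $\{|v-v_0(x)|<r_0(x)\}$ with $v_0$ and $r_0>0$ smooth. Local existence of smooth
solutions is classical \cite{Degond}. In case (b) one applies the same energy method to
the transport equation for the radius of the Fermi surface.

\subsection{Quantum states}
\begin{proposition}\label{ex}
For every solution as in Section~\ref{s:sol}, and for $\e\Lambda$ small, there is a
state with $\cE(0)+\sigma\le C((\e\Lambda)^{1/4}+\Lambda^{-1})$. In case (b) it can be
chosen as the product of a Slater determinant and a Gaussian state of the field.
\end{proposition}

Thus for $\Lambda=N^\alpha$ with $0<\alpha<1/3$, Theorem~\ref{main} gives convergence at
a rate which is a negative power of $N$.

\begin{proof}
We use the notation of the Appendix, where $\eta=\sqrt{\e\Lambda}$. Put
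$\bar A=P_\Lambda\sA$. For the field take the ground state of
$\|\Xi-\p_t\bar A(0)\|^2+\|A-\bar A(0)\|_{H^1}^2$. Its energy is $O((\e\Lambda)^4)$, and
$A-\bar A(0)$ is centered with a translation invariant law.

Let $\Pi=\one_{\{|p|\le R\}}$, whose rank lies between $2N$ and $CN$. If the symbol
$\chi(p)$ equals $1$ on the support of $g_0$, then $D(g_0)=D(\chi)D(g_0)D(\chi)$. By
\eqref{A3}, $\Pi D(g_0)\Pi$ is therefore within $C\eta N$ of $D(g_0)$ in trace norm. A
convex combination with $0$ or with $\Pi$ gives an operator $\omega$ with
\[
0\le\omega\le\Pi,\qquad\tr\omega=N,\qquad\|\omega-D(g_0)\|_{\rm tr}\le C\eta N .
\]
The ordered eigenvalues $\omega_i$ are within $C\eta N$ in $\ell^1$ of those of
$D(g_0)$. In case (b), $D(g_0)$ is a projection, so we may replace $\omega$ by the
projection on its first $N$ eigenvectors.

Select the eigenvectors independently with probabilities $\omega_i$, and condition on
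selecting exactly $N$. For the particles take the resulting mixture of Slater
determinants. The integer mean $N$ is the most likely number of selections
\cite{Darroch}. So the conditioned law has relative entropy at most $\log(CN)$ with
respect to the product law. If $\omega_i'$ are its marginals, the chain rule and
Pinsker's inequality give
\[
S(\Gamma_0)\ge\sum_is(\omega_i')-\log(CN),\qquad
\sum_i(\omega_i'-\omega_i)^2\le\log(CN).
\]
Since $s$ is $\frac12$-H\"older, $\sigma\le C\eta^{1/2}$.

Let $X$ be bounded and self-adjoint. In a Slater determinant the variance of $\av X$ is
at most $\|X\|_{\rm op}^2/N$. Hoeffding's inequality, applied to its mean, then yields
\[
\E\big(\av X-N^{-1}\tr X\omega\big)^2\le C\|X\|_{\rm op}^2\,N^{-1}\log N .
\]
Take $X=\Op b$ and $X=\Pi h_{\bar A}\Pi$. By \eqref{A3}, the first and last terms of
$\cE(0)$ are $O(\eta+\Lambda^{-1})$. Finally take $X=\cos k\cdot x$ and $\sin k\cdot x$.
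With $\rho_\omega=\omega(x,x)/N$ we obtain
\[
\E\|\nabla U-\nabla P_\Lambda\sU\|^2\le C\Lambda N^{-1}\log N+C\|\rho_\omega-\rho_0\|^2 .
\]
This is $O(\eta)$, because $\rho_\omega\le C$ and $\|\rho_\omega-\rho_0\|_{L^1}\le C\eta$.
\end{proof}

\section{Proof of Theorem~\ref{main}}
We first show that the particles retain their entropy, and we control large momenta.
From this we deduce the $L^2$ bound on the fluctuations of velocity averages. That bound
gives a Vlasov equation with a quadratic remainder. We insert this equation in a
modulated energy and conclude by Gronwall's lemma.

Throughout we use the objects of the Appendix: the cells $\alpha=(Q,p)$ of spatial side
$\ell$, their occupation numbers $n_\alpha$, the empirical measure $\mu$, the kernel
$\kappa_y$, and $\eta=\sqrt{\e\Lambda}$.

\subsection{Basic estimates}
\subsubsection{Energy and field equations}
Define the current by $(J,F)=\av{F\circ(p-A)}$ for smooth vector fields $F$. The energy
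is conserved, and computing commutators gives
\begin{equation}\label{Max}
\tfrac d{dt}\E A=\E\,\Xi,\qquad
\tfrac d{dt}\E E=\E[\curl B-P_\Lambda J],\qquad
\tfrac d{dt}\E B=-\E\curl E .
\end{equation}
Similarly $\frac d{dt}\E\|A\|^2=2\E\int A\circ\Xi$. Since $\cE(0)\le1$, on $[0,T]$ we have
\begin{equation}\label{apriori}
\E\big[\cT+\|\Xi\|^2+\|\nabla U\|^2+\|A\|_{H^1}^2\big]\le C .
\end{equation}
These computations concern a Schr\"odinger operator in finitely many variables, and they
are justified in the usual way. Truncating $\|A\|^2$ shows that the dynamics preserves
$\{\Psi\in H^1:\|A\|\Psi\in L^2\}$. All commutators with $\cH$ used below are bounded
forms on this space, and $\Xi$ can be approximated by difference quotients.

By \eqref{apriori} we have $\cE(t)\le C$, so we may assume that $\dd$ is small.

\subsubsection{Propagation of the size condition}
Let $P$ be the joint law of the occupation numbers $(n_\alpha)$ at time $t$, and let
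$S(P)$ be its Shannon entropy. We claim that
\begin{equation}\label{entropy}
\frac{S(P)}N\ge\iint s(g)-\sigma-C\e\Lambda .
\end{equation}
Let $\Gamma^{\rm el}$ and $\Gamma^{\rm ph}$ be the two partial traces of $\Gamma_t$. The
law $P$ is the diagonal of $\Gamma^{\rm el}$ in an orthonormal basis of Slater
determinants. So subadditivity and unitarity give
\[
S(P)\ge S(\Gamma^{\rm el})\ge S(\Gamma_t)-S(\Gamma^{\rm ph})
=S(\Gamma_0)-S(\Gamma^{\rm ph}).
\]
The operator $O=\frac12(\|\Xi\|^2+\|A\|_{H^1}^2)$ is a sum of oscillators with level
spacings $(\e/N)(1+|k|^2)^{1/2}$, at most three for each $k$. Apply the Gibbs
variational principle at inverse temperature $N\e\Lambda$, and use $2\sinh(r/2)\ge r$:
\begin{align*}
S(\Gamma^{\rm ph})&\le N\e\Lambda\,\E\,O
+3\sum_{|k|\le\Lambda}\log\frac1{\e^2\Lambda(1+|k|^2)^{1/2}}\\
&\le CN\e\Lambda+C\Lambda^3\big(1+|\log\e\Lambda|\big)\le CN\e\Lambda .
\end{align*}
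Since $\iint s(g)=\iint s(f_0)$, this proves \eqref{entropy}.

\subsection{Control of large momenta}
\begin{lemma}\label{tail}
For $r\ge1$ we have $\E\,\mu[\one_{\{|p|>r\}}]\le Cr^{-1/5}$.
\end{lemma}
\begin{proof}
Fix $A\in\cA$ and $M\ge1$. Let $V$ be the union of the cubes $Q$ with $\sup_Q|A|>M$.
Since $A=\kappa*A$, we have $\sup_Q|A|^2\le C\varpi*|A|^2$ on $Q$. Hence
$|V|\le CM^{-2}\|A\|^2$.

Let $\Pi_M=\one_{\{h_A\le M\}}$. By the diamagnetic inequality,
$\Pi_M(x,x)\le e\cdot e^{-h_A/M}(x,x)\le CNM^{3/2}$. Moreover
$\one_V\le2\Pi_M\one_V\Pi_M+2h_A/M$. So \eqref{Pauli} gives
\[
\av{\one_V}\le CM^{-1/2}(\|A\|^2+\cT).
\]

Let $\varphi_Q$ be the periodic extension of $\varphi|_Q$. Separating the layer where
the translation crosses $\p Q$, and using the trace inequality at scale $\e$ there, we
get for $|\xi|\le\e$
\[
\|\varphi_Q(\cdot+\xi)-\varphi_Q\|_{L^2(Q)}^2
\le C\frac{|\xi|}\e\int_Q\big(|\varphi|^2+|\e\nabla\varphi|^2\big).
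\]
Average over $|\xi|\le\e/r$ and apply Parseval's identity:
\[
\sum_{|p|>r}|(e_{Q,p},\varphi)|^2\le\frac Cr\int_Q\big(|\varphi|^2+|\e\nabla\varphi|^2\big).
\]
Using this for the cubes outside $V$, we find
$D(\one_{\{|p|>r\}})\le\one_V+Cr^{-1}(h_A+M^2)$. Take $M=r^{2/5}$ and use \eqref{apriori}.
\end{proof}

Choose a smooth $\theta(p)\in[0,1]$, equal to $0$ for $|p|\le R-1$ and to $1$ for
$|p|\ge R$. Put
\[
\chi=1-\theta^2,\qquad\cK=\av{\theta(h_A+1)\theta}\ge0 .
\]
Thus $\cK$ measures the number and the energy of the fast particles. By \eqref{A3},
\begin{equation}\label{fast}
\mu[\one_{\{|p|>R\}}]\le1-\mu[\chi]\le\av{\theta^2}+C\eta\le\cK+C\eta .
\end{equation}
From now on $\bar A,\bar U,\bar E,\bar B$ denote the images of $\sA,\sU,\sE,\sB$ under
$P_\Lambda$. They differ from the latter by $O(\Lambda^{-1})$ in every $C^m$ norm.

\begin{lemma}\label{split}
We have
\begin{align*}
\E\,\cT+1&=\E\,\cK+\E\,\mu\big[\chi(\tfrac12|p-A|^2+1)\big]+O(\eta),\\
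\E(J,\bar E)&=\E\,\mu\big[\chi\,\bar E\cdot(p-A)\big]+O(\E\,\cK+\eta).
\end{align*}
\end{lemma}
\begin{proof}
Both $h_A+1$ and $\bar E\circ(p-A)$ are sums of operators $\zeta(x)M(p)$ and their
adjoints. Here $M$ is a monomial, and $\zeta$ has frequencies at most $2\Lambda$ and
satisfies $\|\zeta\|_{L^1}\le C(1+\|A\|^2)$. We have
\[
\zeta M-\theta\zeta M\theta=\zeta M\chi+[1-\theta,\zeta]M\theta .
\]
The commutator vanishes on momenta $|p|>R+2$. By \eqref{A3} its trace norm is at most
$C\eta N\|\zeta\|_{L^1}$, and so is that of $\zeta M\chi-D(\zeta M\chi)$. Now use
\eqref{Pauli} and \eqref{apriori}. For the second identity use also
$\pm\bar E\circ(p-A)\le C(h_A+1)$.
\end{proof}

\subsection{Fluctuations of velocity averages}
Define the large number $L$ and the small number $\delta$ by
\[
\dd=e^{-82L},\qquad\delta=e^{-L/3}.
\]
Then $\eta$, $\Lambda^{-1}$, $\sigma$ and $\cE(0)^{1/2}$ are at most $e^{-41L}$. We now
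define a function $\phi$, a symbol $\psi$ and a weight $\lambda$.

In case (a) we may assume $2\le\gamma<5/2$. Let $\tau$ be smooth, odd and nondecreasing,
with $\tau(r)=r$ for $|r|\le\frac12$ and $\tau(r)=1$ for $r\ge2$. Set
\[
\phi=L\,\tau\Big(\frac1L\log\frac{1-g}g\Big),\qquad\psi=\phi-L,\qquad
\lambda=L^{(2\gamma-1)/4}.
\]
The characteristic flow is smooth, so \eqref{flat} gives
$|\nabla\phi|\le C(1+|\phi|)^\gamma$ on $[0,T]$. Also $g(1-g)\ge e^{-2L}/4$ wherever
$\phi$ is not locally constant.

In case (b) set $\phi=\Theta(t,x,p-\sA)$, $\psi=\phi-1$ and $\lambda=1$.

In both cases $\psi$ is transported by the classical flow, and
\begin{equation}\label{psi}
\|\psi\|_{C^{20}_{t,x,p}}\le Ce^{40L},\qquad\|\nabla\psi\|_\infty\le C\lambda^4,\qquad
\lambda=o(L).
\end{equation}
For a real symbol $c$, define
\[
Y_c(y)=\mu[\kappa_yc]-g[\kappa_yc],\qquad\cS=\E\av{\Op\psi}-g[\psi].
\]
The next proposition is the main step. It bounds the quadratic quantities $\E\|Y_c\|^2$
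in terms of the one-particle quantity $\cS$.

\begin{proposition}\label{fluct}
For each $t\in[0,T]$ there is a number $\cR\ge0$ such that
\begin{gather}
\cR\le\cS+\tfrac12\lambda^2\,\E\,\cK+C\delta,\label{F1}\\
\E\,\mu[\one_{\{R-1\le|p|\le R\}}]\le C(\lambda^{-1}\cR+\delta).\label{F2}
\end{gather}
Moreover, for every real symbol $c$ with $\|c\|_{C^1}\le e^{4L}$,
\begin{equation}\label{F3}
\E\|Y_c\|^2\le
\begin{cases}C(\cR+\delta)&\text{if }|c|\le1,\\
C\lambda^4(\cR+\delta)&\text{if }|c|\le|\nabla\psi|.\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
A subscript $\alpha$ denotes the value of a function at the point $(x_Q,p)$.

\emph{Case (a).} Put $\Phi=\phi+4\,\one_{\{|p|>R\}}\log|p|$ and $q=(1+e^\Phi)^{-1}$. Let
$P_*$ be the law of independent Bernoulli variables with means $q_\alpha$. Let $N\cR$ be
the relative entropy of $P$ with respect to $P_*$, that is,
\begin{equation}\label{Rdef}
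\cR=-\frac{S(P)}N+\E\,\mu[\Phi]+\frac1N\sum_\alpha\log(1+e^{-\Phi_\alpha})\ge0 .
\end{equation}
All terms are finite by Lemma~\ref{tail}. The last one is a Riemann sum, and it equals
$\iint_{|p|\le R}\log(1+e^{-\phi})+O(\delta)$.

On $\{|p|\le R\}$ we have $s(q)=q\phi+\log(1+e^{-\phi})$. On this set, either $q=g$, or
$q$ and $g$ are within $e^{-L/2}$ of the same endpoint of $[0,1]$. Hence
\[
\iint s(g)=g[\phi]+\iint_{|p|\le R}\log(1+e^{-\phi})+O(\delta).
\]
Splitting at $|p|=e^{5L}$, we get from \eqref{fast} and Lemma~\ref{tail}
\[
\E\,\mu[\one_{\{|p|>R\}}\log|p|]\le5L(\E\,\cK+C\eta)+Ce^{-L}.
\]
Both $\mu$ and $g$ have mass one, so \eqref{A3} and \eqref{psi} give
$\E\,\mu[\phi]-g[\phi]=\cS+O(\delta)$. Inserting these facts and \eqref{entropy} in
\eqref{Rdef}, we obtain $\cR\le\cS+20L\,\E\,\cK+C\delta$. Since $\lambda^2\ge L^{3/2}$,
this proves \eqref{F1}.

For the other two estimates we use the entropy inequality
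\begin{equation}\label{DV}
\E\,F(n)\le N\cR+\log\E_*e^{F(n)},
\end{equation}
where $\E_*$ is the expectation under $P_*$. On $\{R-1\le|p|\le R\}$ we have
$q\le e^{-L}$. Take $F=\frac L2\sum n_\alpha$, summed over this region. The last term of
\eqref{DV} is then at most $CNe^{-L/2}$, and \eqref{F2} follows.

For \eqref{F3}, let
\[
Z_Q=\frac1{N\ell^3}\sum_pc_{Q,p}(n_{Q,p}-q_{Q,p}).
\]
In $g[\kappa_yc]$, replace $g$ by $q$ and then the integral by its Riemann sum. The
error is at most $C(e^{-L/2}\|c\|_\infty+\eta L^\gamma\|c\|_{C^1})\le C\delta$. So
$Y_c(y)=\sum_Q\ell^3\kappa_y(x_Q)Z_Q+O(\delta)$, and \eqref{kappa} with the
Cauchy--Schwarz inequality gives
\begin{equation}\label{YZ}
\|Y_c\|^2\le C\sum_Q\ell^3Z_Q^2+C\delta^2 .
\end{equation}

A Bernoulli variable with mean $q=(1+e^\phi)^{-1}$ satisfies
\begin{equation}\label{KS}
\log\E_*e^{r(n-q)}\le\frac{Cr^2}{1+|\phi|}\qquad(r\in\R).
\end{equation}
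This is a weak form of the Kearns--Saul inequality \cite{KS}. To check it, note that the
left side vanishes to second order at $r=0$, and that its second derivative is at most
$e^{-|\phi-r|}$. This settles the cases $|\phi|\le1$ and $|r|\le|\phi|/2$. Otherwise the
left side is at most $|r|\le2r^2/|\phi|$.

Let $m_c=\sup c^2/(1+|\phi|)$. Each $Z_Q$ has at most $CN\ell^3$ terms, so \eqref{KS}
gives $\E_*e^{rZ_Q}\le\exp(Cm_cr^2/(N\ell^3))$. Integrating in $r$ against a Gaussian,
we find $C_1$ such that $\E_*\exp(N\ell^3Z_Q^2/(C_1m_c))\le2$. Under $P_*$ the
$\ell^{-3}$ variables $Z_Q$ are independent. Therefore \eqref{DV} yields
\[
\E\sum_Q\ell^3Z_Q^2\le C_1m_c\Big(\cR+\frac{\log2}{N\ell^3}\Big)\le Cm_c(\cR+\eta^3).
\]
If $|c|\le1$ then $m_c\le1$. If $|c|\le|\nabla\psi|$ then
$m_c\le CL^{2\gamma-1}=C\lambda^4$. This proves \eqref{F3}.

\emph{Case (b).} Put $q=g$ and
\[
\cR_Q=\frac1{N\ell^3}\sum_p|\phi_{Q,p}|\,|n_{Q,p}-q_{Q,p}|,\qquad
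\cR=\E\sum_Q\ell^3\cR_Q .
\]
Since $0\le n_\alpha\le1$, we have
$|\phi_\alpha||n_\alpha-q_\alpha|=\phi_\alpha(n_\alpha-q_\alpha)$. Thus
$\cR=\cS+O(\eta)$, which gives \eqref{F1}. Estimate \eqref{F2} holds because $\phi=1$ on
the region in question.

By the condition on $\nabla_v\Theta$, for each $Q$ and $r>0$ at most $CN\ell^3(r+\eta)$
momenta $|p|\le R$ satisfy $|\phi_{Q,p}|\le r$. In particular the cells that meet
$\{\phi=0\}$ contribute $O(\eta)$ to Riemann sums, so \eqref{YZ} still holds. The same
count gives $|Z_Q|\le C\|c\|_\infty(r+\eta+\cR_Q/r)$. Optimizing in $r$, we get
$Z_Q^2\le C\|c\|_\infty^2(\cR_Q+\eta^2)$, and \eqref{F3} follows.
\end{proof}

\subsection{The Vlasov equation with a quadratic remainder}
Write $\{h,b\}=\nabla_ph\cdot\nabla_xb-\nabla_xh\cdot\nabla_pb$, and set
\begin{gather*}
a=A-\bar A,\qquad u=U-\bar U,\qquad w=p-\bar A,\\
\cL b=\p_tb+\{\tfrac12|w|^2+\bar U,b\},\qquad b_0=\chi\,(\tfrac12|w|^2+1),\\
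\cW=\tfrac12\|E-\bar E\|^2+\tfrac12\|B-\bar B\|^2
=\tfrac12\big(\|\Xi-\p_t\bar A\|^2+\|\nabla u\|^2+\|\nabla a\|^2\big).
\end{gather*}
The quantity we shall control is
\[
\cG=\E\big[\cK+\cW+\lambda^2\|a\|^2\big]+\lambda^{-2}\cR+\delta .
\]

\begin{lemma}\label{vlasov}
For $b=b_0$ and for $b=\psi$,
\[
\tfrac d{dt}\E\av{\Op b}=\E\,\mu[\cL b]+\E\,g[\{u-a\cdot w,b\}]+r_b,
\]
where $|r_{b_0}|\le C\lambda\cG$ and $|r_\psi|\le C\lambda^3\cG$.
\end{lemma}

\begin{proof}
\emph{Step 1: the commutators.} Fix $A\in\cA$, and write
$h_A=\frac12|p|^2-A\cdot p+\frac12|A|^2$. We have
$\frac i\e[\frac12|p|^2,\Op b]=\Op(p\cdot\nabla_xb)$. Since $\dv A=0$,
\[
\frac i\e[A\cdot p,\Op b]=A\cdot\Op(\nabla_xb)
+\sum_l\frac i\e\Big[A_l,\Op\Big(p_lb+\frac{i\e}2\p_{x_l}b\Big)\Big].
\]
Apply \eqref{A3} and \eqref{A4} with $\zeta=1$, $A_l$ and $|A|^2$. All these functions
have $W^{1,1}$ norm at most $C(1+\|A\|_{H^1}^2)$. We obtain
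\[
\Big\|\frac i\e[h_A,\Op b]-D\big(\{\tfrac12|p-A|^2,b\}\big)\Big\|_{\rm tr}
\le C\eta N\|b\|_{C^{20}}(1+\|A\|_{H^1}^2).
\]

For the Coulomb energy, let $\zeta_n$ be a real orthonormal basis of eigenfunctions of
$-\Delta$ for the eigenvalues $0<\nu_n\le\Lambda^2$. Then
$U=\sum\nu_n^{-1}\av{\zeta_n}\zeta_n$ and $\|\nabla U\|^2=\sum\nu_n^{-1}\av{\zeta_n}^2$.
So \eqref{A2} gives the exact identity
\[
\frac{iN}\e\Big[\tfrac12\|\nabla U\|^2,\av{\Op b}\Big]
=-\int_0^1\!\!\int\nabla U(y)\circ\av{T_{y,r}(\nabla_pb)}\,dy\,dr .
\]
The rest of $\cH$ commutes with $\av{\Op b}$. By Lemma~\ref{cells}, \eqref{Pauli},
\eqref{apriori} and \eqref{psi}, we conclude that
\begin{align*}
\tfrac d{dt}\E\av{\Op b}={}&\E\,\mu\big[\p_tb+\{\tfrac12|p-A|^2,b\}\big]\\
&-\E\int\nabla U(y)\circ\mu[\kappa_y\nabla_pb]\,dy+O(\delta).
\end{align*}

\emph{Step 2: expansion around the classical fields.} Insert $U=\bar U+u$ and
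$\frac12|p-A|^2=\frac12|w|^2-a\cdot w+\frac12|a|^2$. The terms containing neither $a$
nor $u$ give $\E\,\mu[\cL b]$.

Each linear term has the form
\[
\E\int\zeta(y)\circ\mu[\kappa_yc]\,dy=\E\,g[\zeta c]+\E\int\zeta(y)\circ Y_c(y)\,dy .
\]
Here $\zeta$ is a component of $a$, $\nabla a$ or $\nabla u$, and $c$ is a symbol with
$|c|\le C|\nabla b|$ and $\|c\|_{C^1}\le C\|b\|_{C^2}\le Ce^{4L}$. The terms
$\E\,g[\zeta c]$ add up to $\E\,g[\{u-a\cdot w,b\}]$. The Cauchy--Schwarz inequality for
states, which needs no commutativity, bounds the other terms by
$(\E\|\zeta\|^2\,\E\|Y_c\|^2)^{1/2}$. Now $\E\|\zeta\|^2\le2\cG$ and
$\cR+\delta\le\lambda^2\cG$. So \eqref{F3} gives the bound $C\lambda\cG$ for $b=b_0$,
and $C\lambda^3\cG$ for $b=\psi$.

The quadratic term is $-\frac12\E\int\nabla|a|^2(y)\cdot\mu[\kappa_y\nabla_pb]\,dy$. By
\eqref{Linf} it is at most
\[
C\|\nabla b\|_\infty\,\E\big[\|a\|\,\|\nabla a\|\big]\le C\|\nabla b\|_\infty\lambda^{-1}\cG .
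\]
In view of \eqref{psi}, this completes the proof.
\end{proof}

\subsection{The modulated energy}
Let
\[
\cM=\E\big[\cT+1-\av{\Op b_0}+\cW+(a,\sj)\big],\qquad
\cF=\cM+K\lambda^2\,\E\|a\|^2+\lambda^{-2}\cS .
\]

\begin{lemma}\label{mod}
If the constant $K$ is large enough, then
\[
\cG\le2\cF+C\delta,\qquad\frac{d\cF}{dt}\le C\lambda\cG .
\]
\end{lemma}

\begin{proof}
\emph{Lower bound.} We have $\int\chi wg\,dp=\sj+O(\Lambda^{-1})$. So Lemma~\ref{split}
and \eqref{A3} give
\[
\cM=\E\Big[\cK+\cW+\tfrac12\mu[\chi|a|^2]-\sum_l(a_l,Y_{\chi w_l})\Big]+O(\delta).
\]
The third term is nonnegative. By \eqref{F3}, the expectation of the last one is at most
$\frac12\lambda^{-2}(\cR+\delta)+C_2\lambda^2\E\|a\|^2$ in absolute value. By \eqref{F1},
$\lambda^{-2}\cS\ge\lambda^{-2}\cR-\frac12\E\,\cK-C\delta$. The first inequality follows
with $K=C_2+1$.

\emph{Derivative of $\cM$.} Write
\[
\cT+\cW=\cH-(E,\bar E)-(B,\bar B)+\tfrac12\|\bar E\|^2+\tfrac12\|\bar B\|^2 .
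\]
The fields $\bar E,\bar B$ solve Maxwell's equations with current $P_\Lambda\sj$. By
\eqref{Max} and conservation of energy,
$\frac d{dt}\E[\cT+\cW]=\E[(J,\bar E)+(E-\bar E,\sj)]$. Since
$\frac d{dt}\E\,a=-\E[E-\bar E+\nabla u]$, we get
\begin{equation}\label{d1}
\tfrac d{dt}\E\big[\cT+\cW+(a,\sj)\big]
=\E\big[(J,\bar E)+(a,\p_t\sj)-(\nabla u,\sj)\big].
\end{equation}

Next we evaluate the two main terms of Lemma~\ref{vlasov} for $b=b_0$. First,
\begin{equation}\label{d2}
\cL b_0=\chi\,\bar E\cdot w+(\tfrac12|w|^2+1)\cL\chi .
\end{equation}
Second, for a time-independent vector field $F$ we have
$\cL(F\cdot w)=F\cdot\bar E+\{\frac12|w|^2,F\cdot w\}$. Hence the classical Vlasov
equation gives
\[
(F,\p_t\sj)=g[F\cdot\bar E]-g[\{F\cdot w,\tfrac12|w|^2\}]+O(\Lambda^{-1}\|F\|_{H^1}).
\]
At each fixed time apply this with $F=\E\,a$. As $\chi=1$ near the support of $g$,
\begin{equation}\label{d3}
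\E\,g[\{u-a\cdot w,b_0\}]
=\E\big[(a,\p_t\sj)-(\nabla u,\sj)-g[\chi\,a\cdot\bar E]\big]+O(\delta).
\end{equation}

Subtract the identity of Lemma~\ref{vlasov} from \eqref{d1}, and use \eqref{d2},
\eqref{d3} and Lemma~\ref{split}. The terms of first order cancel, and we are left with
\[
\frac{d\cM}{dt}=-\E\sum_l(a_l,Y_{\chi\bar E_l})
-\E\,\mu\big[(\tfrac12|w|^2+1)\cL\chi\big]-r_{b_0}+O(\E\,\cK+\delta).
\]
The first term is $O(\cG)$ by \eqref{F3}. The function $\cL\chi$ is bounded and
supported in $\{R-1\le|p|\le R\}$, so the second term is $O(\lambda\cG)$ by \eqref{F2}.
Hence $d\cM/dt\le C\lambda\cG$.

\emph{The remaining terms.} We have
\[
\lambda^2\tfrac d{dt}\E\|a\|^2=2\lambda^2\,\E\int a\circ(\Xi-\p_t\bar A)\le C\lambda\cG .
\]
Since $\psi$ and $g$ are transported by the classical flow, $g[\psi]$ is constant and
$|\cL\psi|\le C\Lambda^{-1}\|\nabla\psi\|_\infty\le C\delta$. Moreover $g\nabla\psi$ is
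the gradient of a compactly supported Lipschitz function. This is a function of $g$ in
case (a), and it is $\min(\phi,0)$ in case (b). Therefore $g[\{h,\psi\}]=0$ for every
smooth $h(x,p)$. Lemma~\ref{vlasov} now gives $|d\cS/dt|\le C\lambda^3\cG$.
\end{proof}

\subsection{Conclusion}
The definition of $\cE(0)$ and \eqref{psi} give
$\cF(0)\le Ce^{40L}\dd^{1/2}\le C\delta$. By Lemma~\ref{mod} and Gronwall's lemma,
$\cG\le Ce^{C\lambda}\delta$ on $[0,T]$. Since $\lambda=o(L)$, which is where
$\gamma<5/2$ is needed, we obtain
\[
\E\big[\cW+\|a\|^2\big]+\cR\le Ce^{-L/4}.
\]
This bounds the field term of $\cE(t)$. For a real symbol with $\|b\|_{C^{20}}\le1$ we
have
\[
\av{\Op b}-g[b]=\int Y_b(y)\,dy+O(\eta)
\]
in operator norm. So \eqref{F3} bounds the first term of $\cE(t)$ by $Ce^{-L/4}$.

Finally, the quantum and classical total energies are both conserved, and they differ
initially by $O(\dd^{1/2})$. The field energies differ by $O(e^{-L/8})$ at all times,
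and hence so do the kinetic energies. Thus
$\cE(t)\le Ce^{-L/8}=C\dd^{1/656}$. \qed

\appendix
\section{Phase-space cells and one-particle operators}
The statements here hold for symbols supported in any fixed ball of momenta. Write
$b(x,p)=\int\hat b(x,z)e^{iz\cdot p}dz$. The Weyl quantization acts on periodic
functions by
\[
(\Op b)\varphi(x)=\int_{\R^3}\hat b(x+\tfrac\e2z,z)\,\varphi(x+\e z)\,dz .
\]
On antisymmetric functions, the Pauli principle and the singular value decomposition give
\begin{equation}\label{Pauli}
\|\av X\|_{\rm op}\le N^{-1}\|X\|_{\rm tr}.
\end{equation}

Let $\eta=\sqrt{\e\Lambda}$ be small, and let $\ell^{-1}=\lceil\sqrt{\Lambda/\e}\,\rceil$.
Then $\ell\Lambda$ and $\e/\ell$ are both comparable to $\eta$. Divide $\T$ into cubes
$Q$ of side $\ell$ with centers $x_Q$. The functions
\[
e_\alpha=\ell^{-3/2}\one_Qe^{ip\cdot x/\e},\qquad
\alpha=(Q,p),\quad p\in(2\pi\e/\ell)\mathbb Z^3,
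\]
form an orthonormal basis. Each corresponds to a phase-space cell of volume $1/N$ and
diameter $O(\eta)$. The occupation numbers
$n_\alpha=\sum_j(|e_\alpha\rangle\langle e_\alpha|)_j$ take the values $0$ and $1$. They
commute with each other and with $A$, and their sum is $N$. We put
\[
D(b)=\sum_\alpha b(x_Q,p)|e_\alpha\rangle\langle e_\alpha|,\qquad
\mu[b]=\av{D(b)}=\frac1N\sum_\alpha b(x_Q,p)\,n_\alpha .
\]

Let $\kappa$ have Fourier coefficients $\kappa_0(k/\Lambda)$, where
$\kappa_0\in C_c^\infty(\R^3)$ is real, even, and equal to $1$ on the ball of radius $2$.
Put $\kappa_y=\kappa(\cdot-y)$. Then $\zeta=\int\zeta(y)\kappa_y\,dy$ whenever $\zeta$
has frequencies at most $2\Lambda$. With $\varpi(x)=\Lambda^3(1+\Lambda\dist(x,0))^{-4}$,
\begin{equation}\label{kappa}
|\nabla^m\kappa|\le C_m\Lambda^m\varpi,\qquad
\int\varpi+\sup_y\sum_Q\ell^3\varpi(x_Q-y)\le C .
\end{equation}
Since $n_\alpha\le1$, every symbol $c$ satisfies
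\begin{equation}\label{Linf}
|\mu[\kappa_yc]|\le C\|c\|_\infty .
\end{equation}
For $y\in\T$ and $r\in[0,1]$, define
\[
T_{y,r}(b)\varphi(x)=\int_{\R^3}\kappa_y(x+r\e z)\,\hat b(x+\tfrac\e2z,z)\,\varphi(x+\e z)\,dz .
\]

\begin{lemma}\label{cells}
Uniformly in $y$ and $r$, we have
$\|T_{y,r}(b)-D(\kappa_yb)\|_{\rm tr}\le C\eta N\|b\|_{C^{15}}$.
\end{lemma}
\begin{proof}
Let $\|b\|_{C^{15}}=1$. Then $\hat b$ and its derivatives up to order $5$ are
$O((1+|z|)^{-10})$. If $\varphi_Q$ is the $\ell$-periodic extension of $\varphi|_Q$, then
\[
D(\kappa_yb)\varphi(x)=\int\kappa_y(x_Q)\,\hat b(x_Q,z)\,\varphi_Q(x+\e z)\,dz,\qquad x\in Q .
\]
Subdivide the cubes $Q$ into cubes $I$ with side in $[\e,2\e]$, and extend this tiling
to $\R^3$. Suppose that an operator from $L^2(I')$ to $L^2(I)$ has a kernel with
$|(\e\nabla_x)^mK(x,x')|\le M\e^{-3}$ for $m\le4$. Then its trace norm is at most $CM$,
because the embedding of $H^4$ in $L^2$ on the unit cube is trace class. Put
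$d_{II'}=1+\dist(I,I')/\e$.

First, for $x\in Q$, replace the coefficient in $T_{y,r}(b)$ by
$\kappa_y(x_Q)\hat b(x_Q,z)$. By \eqref{kappa} the change is at most
$C\ell\Lambda\,\varpi(x_Q-y)(1+|z|)^{-5}$. The same bound holds after applying
$(\e\nabla_x)^m$, $m\le4$, at fixed $x'=x+\e z$. Indeed each derivative either acts on
the second variable of $\hat b$ or produces a factor $O(\e\Lambda)$. The total error in
trace norm is at most
\[
C\ell\Lambda\sum_Q\varpi(x_Q-y)\sum_{I\subset Q}\sum_{I'}d_{II'}^{-5}\le C\ell\Lambda N .
\]
Next replace $\varphi$ by $\varphi_Q$. This affects only the cubes $I'\not\subset Q$,
and both maps $\varphi\mapsto\varphi|_{I'}$ and $\varphi\mapsto\varphi_Q|_{I'}$ are
contractions. The error is at most
\[
C\sum_Q\varpi(x_Q-y)\sum_{I\subset Q}\sum_{I'\not\subset Q}d_{II'}^{-5}
\le C\sum_Q\varpi(x_Q-y)\Big(\frac\ell\e\Big)^2\le C\frac\e\ell N .\qedhere
\]
\end{proof}

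Let $\zeta$ have frequencies at most $2\Lambda$. Then $\zeta\Op b$ and $(\Op b)\zeta$
are equal to $\int\zeta(y)T_{y,r}(b)\,dy$ with $r=0$ and $r=1$ respectively. Since
$iz\hat b=\widehat{\nabla_pb}$, we also have
\begin{equation}\label{A2}
\frac i\e[\zeta,\Op b]=-\int_0^1\!\!\int\nabla\zeta(y)\cdot T_{y,r}(\nabla_pb)\,dy\,dr .
\end{equation}
Lemma~\ref{cells} therefore gives
\begin{gather}
\|\zeta\Op b-D(\zeta b)\|_{\rm tr}+\|(\Op b)\zeta-D(\zeta b)\|_{\rm tr}
\le C\eta N\|\zeta\|_{L^1}\|b\|_{C^{15}},\label{A3}\\
\Big\|\frac i\e[\zeta,\Op b]+D(\nabla\zeta\cdot\nabla_pb)\Big\|_{\rm tr}
\le C\eta N\|\nabla\zeta\|_{L^1}\|b\|_{C^{15}}.\label{A4}
\end{gather}

\end{document}
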